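\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}
\newcommand\su{\subseteq}
\newcommand\sm{\setminus}
\newcommand\rk{\operatorname{rk}}
\newcommand\crk{\operatorname{crk}}
\newcommand\spn{\operatorname{span}}
\newcommand\EE{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\cQ{\mathcal{Q}}

\title{Packing transversal bases with a cube-root error term\\ in Rota's basis conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rota's basis conjecture predicts that any $n$ bases of a matroid of rank $n$ can be rearranged into $n$ disjoint transversal bases. Montgomery and Sauermann proved that $(1-o(1))n$ disjoint transversal bases can always be found. We show that there are always $n-O(n^{1/3}\log^8 n)$ of them, in every matroid. The error term is well below $\sqrt n$, the size of the fluctuations caused by independent random choices. The main new tool is a rounding procedure that removes one almost transversal basis at a time while keeping the remaining elements evenly spread over the matroid.
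\end{abstract}

\section{Introduction}

Let $B_1,\dots,B_n$ be bases of a matroid of rank $n$. A \emph{transversal basis} is a basis that takes exactly one element from each $B_i$. An element lying in several of the $B_i$ is counted once for each of them. The following conjecture was made by Rota in 1989 (see~\cite{HR}).

\begin{conjecture}[Rota's Basis Conjecture]\label{conj:rota}
Any $n$ bases of a rank-$n$ matroid have $n$ disjoint transversal bases.
\end{conjecture}

The conjecture is open even for vector spaces. In characteristic zero it holds when $n-1$ or $n+1$ is an odd prime, by work of Huang and Rota~\cite{HR}, Drisko~\cite{Dr} and Glynn~\cite{Gl}. For recent developments of this algebraic approach, see Ercan~\cite{Er}.

For general matroids, much of the work has been on the \emph{packing problem}, which asks how many disjoint transversal bases can be guaranteed. Geelen and Webb~\cite{GW} found $\Omega(\sqrt n)$, Dong and Geelen~\cite{DG} found $\Omega(n/\log n)$, and Buci\'c, Kwan, Pokrovskiy and Sudakov~\cite{BKPS} found $(1/2-o(1))n$. Pokrovskiy~\cite{Po} obtained $(1-o(1))n$ disjoint independent partial transversals, each of size $(1-o(1))n$. Montgomery and Sauermann then solved the problem asymptotically.

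\begin{theorem}[\cite{MS}]\label{thm:MS}
Any $n$ bases of a rank-$n$ matroid have $(1-o(1))n$ disjoint transversal bases.
\end{theorem}

They also showed that $(1+o(1))n$ transversal bases suffice to cover all the elements. Arndt, Moseley, Pruhs, Swamy and Zlatin~\cite{AMPSZ} have since improved the covering bound to $n+O(n^{4/5}\log^{1/5}n)$. A covering bound does not by itself give a packing bound, since every basis in the cover may overlap with others.

\subsection{Our results}

We prove Theorem~\ref{thm:MS} with an error term of order $n^{1/3+o(1)}$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every $n\ge2$, any $n$ bases of a rank-$n$ matroid have at least $n-Cn^{1/3}(\log n)^8$ disjoint transversal bases.
\end{theorem}

This does not settle Conjecture~\ref{conj:rota}. The exponent $1/3$ comes from a trade-off in our rounding procedure, which is explained in Section~\ref{sec:outline}.

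From~\cite{MS} we take the overall plan of building large independent partial transversals and then completing them from a random reservoir. As in~\cite{AMPSZ}, we build these sets by repeatedly rounding an almost uniform fractional solution. Both stages have to be carried out differently in order to reach an error term below $\sqrt n$.

\section{Preliminaries}\label{sec:prelim}

We use standard matroid terminology, as in~\cite{Ox}. After introducing parallel copies and deleting unused elements, we may assume that our matroid $M$ has ground set $\Omega=B_1\cup\dots\cup B_n$, with the $B_i$ disjoint. The elements of $B_i$ have \emph{colour} $i$, and a set is \emph{rainbow} if its elements have distinct colours. We write $\crk(S)=n-\rk(S)$. A \emph{flat} is a set equal to its span. Every basis has at least $\crk(H)$ elements outside a flat $H$. A \emph{completion} of an independent set $T$ is a set $X$ of size $\crk(T)$ such that $T\cup X$ is a basis.

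Throughout, $n$ is larger than a suitable absolute constant, and
\[L=\ln n.\]
For a vector $y$ we write $y(S)=\sum_{e\in S}y_e$. We use the same letter for a minor of $M$ and for its ground set.

A \emph{fractional basis} of a matroid $P$ is a vector $y\ge0$ with $y(P)=\rk_P(P)$ and $y(S)\le\rk_P(S)$ for all $S\su P$. A matroid $P$ of rank $\rho\ge1$ has \emph{density} $d=|P|/\rho$. It is \emph{uniformly dense} if the constant vector $1/d$ is a fractional basis. In that case $|P\sm G|\ge d(\rho-\rk_P G)$ for all $G\su P$.

A \emph{layering} of a spanning set $W\su\Omega$ is an ordered partition $W=P_1\cup\dots\cup P_l$. The \emph{layer} $P_j$ carries the matroid $(M/(P_1\cup\dots\cup P_{j-1}))|P_j$. Choosing a basis of each layer gives a basis of $M$. To \emph{split} a layer $P$ at $S\su P$ is to replace it by the consecutive layers $S$ and $P\sm S$, which carry $P|S$ and $P/S$. Splitting a layer does not affect the other layers. Neither does deleting elements from a layer, provided its rank is preserved.

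The next three lemmas are proved in Section~\ref{sec:simple}. The first is the matroid form of the cut-counting bound of Karger and Stein~\cite{KS}; see also~\cite{Ka,Qu}.

\begin{lemma}\label{lem:count}
Let $P$ be a matroid of rank $\rho\le n$ with at most $n^2$ elements. Let $d>0$, and suppose that $|P\sm G|\ge d(\rho-\rk_PG)$ for every flat $G$. Then $\sum_G n^{-20|P\sm G|/d}\le n^{-5}$, where the sum is over the proper flats of $P$.
\end{lemma}

The first part of the next lemma is the classical principal partition (see~\cite{Fu}), which is closely related to the deadlocks of~\cite{MS}.

\begin{lemma}\label{lem:split}
Every loopless matroid $P$ of rank $\rho\ge1$ has flats $\emptyset=G_0\subsetneq\dots\subsetneq G_l=P$ such that the minors $(P|G_j)/G_{j-1}$ are uniformly dense, with densities $d_1\ge\dots\ge d_l$. Let $\rho_1,\dots,\rho_l$ be their ranks and let $d=|P|/\rho$. If $\Theta\ge0$ and every flat $G$ satisfies
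\[|G|-d\rk_PG\le\Theta\min(\rk_PG,\ \rho-\rk_PG),\]
then $|d_j-d|\le2\Theta\ln(\rho/\rho_j)$ for every $j$.
\end{lemma}

\begin{lemma}\label{lem:completion}
Let $U$ be a basis, and let $T$ be a random independent set with $\EE\crk(T\cup H)\le\gamma\crk(H)$ for all $H\su\Omega$. Then one can choose a random completion $X\su U$ of $T$ so that $\PP(u\in X)\le\gamma$ for all $u\in U$.
\end{lemma}

We also use Greene's exchange theorem~\cite{Gr}: if $B,B'$ are disjoint bases and $X\su B$, then there is $Y\su B'$ such that $(B\sm X)\cup Y$ and $(B'\sm Y)\cup X$ are both bases.

Finally, we need two standard tail bounds. A binomial variable $\xi$ satisfies Bernstein's inequality, $\PP(|\xi-\EE\xi|\ge t)\le2\exp(-t^2/(2\operatorname{Var}\xi+t))$. Next, let $\xi_1,\xi_2,\ldots\in[0,b]$ be revealed one at a time, and suppose that their conditional expectations given the past always sum to at most $\mu$. Since $e^x\le1+2x$ on $[0,1]$, we have $\EE\exp(\sum\xi_j/b)\le e^{2\mu/b}$, and so
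\begin{equation}\label{eq:tail}
\PP\Big(\sum\xi_j\ge2\mu+bz\Big)\le e^{-z}.
\end{equation}

\section{Proof outline}\label{sec:outline}

The proof rests on two key lemmas. One produces almost transversal bases whose defects are evenly spread, and the other repairs these defects.

\subsection{Almost transversal bases}

\begin{defn}
A set $W\su\Omega$ is \emph{$(k,\Delta)$-balanced} if it has between $k-\Delta$ and $k+\Delta$ elements of each colour, and every flat $H$ satisfies
\[|W\cap H|\le(k+\Delta)\rk(H)\qquad\text{and}\qquad|W\sm H|\ge(k-\Delta)\crk(H).\]
\end{defn}

\begin{defn}
A \emph{frame} is a sequence of $N\ge n/50$ bases $U_1,\dots,U_N$ such that no colour appears on two of them. A \emph{$D$-sparse family} for this frame consists of disjoint rainbow independent sets $T_1,\dots,T_t$, together with a completion $X_{c,a}\su U_a$ of $T_c$ for all $c$ and $a$, such that
\begin{itemize}[nosep]
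\item each colour is missing from at most $D$ of the sets $T_c$, and
\item each element lies in at most $D$ of the sets $X_{c,a}$.
\end{itemize}
We call $t$ the \emph{size} of the family.
\end{defn}

\begin{lemma}\label{key:peel}
Let $k\le n$ be a positive integer, let $\Delta\ge10^4n^{1/3}L^2$, and let $W$ be $(k,\Delta)$-balanced. Then, for every frame, there is a $30\Delta L^2$-sparse family of subsets of $W$ whose size is between $k-2\Delta L^2$ and $k$.
\end{lemma}

To prove this, we keep the unused elements in uniformly dense layers of nearly equal density. In each round we remove a basis of every layer. This lowers each density by exactly one, so no random error builds up. A layer may cease to be uniformly dense, and then we split it using Lemma~\ref{lem:split}. Layers are never merged, so the errors $2\Theta\ln(\rho/\rho_j)$ telescope to at most $2\Theta L$, however many rounds there are.

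To keep $\Theta$ small, the basis we remove must not take too many elements outside any flat of a layer. To achieve this we let it repeat a few colours. For a parameter $K$, the rounding procedure in Section~\ref{sec:round} gives $\Theta\approx K$ at the cost of a probability of $K^{-2}$ per round that a given colour is repeated. Ignoring logarithms, the two total errors are $K$ and $n/K^2$, and they balance at $K=n^{1/3}$.

\subsection{Completing the bases}

Let us say that a set $R$ is \emph{$m$-typical} for a collection $\cQ$ of sets if
\[\frac{m|Q|}{2n}\le|Q\cap R|\le\frac{2m|Q|}{n}\qquad\text{for all }Q\in\cQ.\]

\begin{lemma}\label{key:complete}
Let $D\ge1$ and $m\ge\max(n^{1/3}L^4,10^6DL)$. Let $T_1,\dots,T_t$ be a $D$-sparse family for a frame $U_1,\dots,U_N$, where $t\le\min(n,Dm/L^3)$. Then there are a collection $\cQ_0$ of subsets of $\Omega$, which does not depend on the frame or the family, and a collection $\cQ_1$ of subsets of $U_1\cup\dots\cup U_N$, such that
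\begin{equation}\label{eq:tests}
\sum_{Q\in\cQ_0\cup\cQ_1}\exp\Big(-\frac{m|Q|}{nL}\Big)\le\frac1n
\end{equation}
and the following holds. Suppose that $R$ is disjoint from $T_1,\dots,T_t$ and is $m$-typical for $\cQ_0\cup\cQ_1$. Then there is $R^*\su R$ such that $T_1\cup\dots\cup T_t\cup R^*$ contains $t$ disjoint transversal bases, and
\begin{equation}\label{eq:used}
|R^*\cap Q|\le10^5DL\cdot|Q|/n
\end{equation}
whenever $Q$ is a colour class or the complement of a flat.
\end{lemma}

Here each defect is repaired along a short augmenting path, chosen at random from many disjoint ones. With $t\approx n$ and $D\approx n^{1/3}$, the reservoir needs about $n^{2/3}$ elements of each colour, which is too many to throw away. However, a random set of this size has fluctuations of only about $n^{1/3}$, and by \eqref{eq:used} it is still balanced after use. We therefore apply both lemmas a second time, to what remains of the reservoir. The second reservoir needs only about $n^{1/3}$ elements of each colour. The details are in Section~\ref{sec:main}.

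\section{Rounding a fractional basis}\label{sec:round}

This section proves the lemma that supplies one round of the process above.

\begin{lemma}\label{lem:round}
Let $K\ge2$ be an integer and let $0\le\eta<1$. Consider a layering of a set $W$, and a vector $x\in[0,1/K)^W$ that restricts to a fractional basis of each layer. Suppose that $s_i:=x(B_i\cap W)\le1+\eta$ for every colour $i$. Then there are random sets $Z\su T\su W$ such that $T$ consists of a basis of each layer, $T\sm Z$ has exactly one element of each colour appearing on $T$, and the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For each colour $i$ we have $|Z\cap B_i|\le2$,
\[\EE|Z\cap B_i|\le\eta+K^{-2}\qquad\text{and}\qquad\PP(T\cap B_i=\emptyset)\le\max(0,1-s_i)+K^{-2}.\]
\item For each $H\su\Omega$ we have $\EE\crk((T\sm Z)\cup H)\le(\eta+K^{-2})\crk(H)$.
\item For each $C\su W$ and $z>0$ we have $\PP(|T\cap C|\ge2Kx(C)+400KLz)\le e^{-z}$.
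\end{enumerate}
\end{lemma}

The proof uses three known devices: randomised rounding along cycles~\cite{GKPS}, splitting a matroid at tight sets~\cite{LOSZ}, and cutting long alternating paths to gain concentration~\cite{CVZ}. Cutting every path of length $K$ would lead to defects with probability $1/K$. We cut only next to elements of value below $1/K$, and this gains a second factor of $K$.

\subsection{The procedure}

We change a vector $y$, initially equal to $x$, until it is integral. We also refine the layering. The current layers are called \emph{blocks}, and $y$ always restricts to a fractional basis of each block. Whenever a block $P$ has a non-empty proper subset $S$ with $y(S)=\rk_P(S)$, we split $P$ at $S$. Then $y$ restricts to fractional bases of both new blocks.

Call an element \emph{fractional} if its value lies in $(0,1)$. Once no further split is possible, the fractional elements are exactly those in blocks with at least two elements. Indeed, such a block could be split at $\{e\}$ if $y_e=1$, and at the complement of $\{e\}$ if $y_e=0$. Moreover, any sufficiently small change to the fractional values that preserves the total of each block leaves a fractional basis on each block.

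An element is \emph{small} as long as its value has never reached $1/K$. Some colours will be \emph{released}, and they stay released. The \emph{total} of colour $i$ is $y(B_i\cap W)$. A colour is \emph{free} if
\begin{itemize}[nosep]
\item it is released, or
\item its total lies in $(0,1)$, or
\item its total lies in $(1,2)$ and one of its elements has value $1$.
\end{itemize}
Otherwise it is \emph{locked}. The total of a colour will not change while it is locked, and the total of an unreleased colour will never pass through an integer. So a locked colour either has an integer total, or has total $s_i\in(1,2)$ and no element of value $1$. In both cases,
\begin{equation}\label{eq:locked}
\text{if a locked colour has fractional elements, their values sum to at least $1$.}
\end{equation}

Form a bipartite multigraph $\Gamma$ as follows. One side consists of the blocks with at least two elements. The other consists of the locked colours that have fractional elements, and one further vertex, the \emph{root}. Each fractional element is an edge. It joins its block to its colour if that colour is locked, and to the root otherwise. There are at most $2n+1$ vertices, and all of them except possibly the root have degree at least two.

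A \emph{thread} is a path, possibly with equal ends, whose internal vertices have degree two and are not the root. While $\Gamma$ has an edge, we perform one of the following two steps, and then make all possible splits.

\medskip\noindent\textbf{Move.} Suppose that $\Gamma$ has a cycle with at most $100KL$ small edges. Let $\chi$ be alternately $+1$ and $-1$ on the cycle and zero elsewhere. Consider the real numbers $\delta$ for which $y+\delta\chi$ is a fractional basis of each block, no small element exceeds $1/K$, and the total of each unreleased colour stays between its current floor and ceiling. They form a compact interval with $0$ in its interior. Choose an endpoint $\delta$ at random so that $\EE\delta=0$, and replace $y$ by $y+\delta\chi$.

\medskip\noindent\textbf{Cut.} Suppose that there is no such cycle. Then some thread has more than $10K$ small edges. This is clear if a component of $\Gamma$ is a cycle. Otherwise, suppress all vertices of degree two other than the root. All vertices except possibly the root now have degree at least three, so there is a cycle of length at most $2\log_2(2n+1)+3\le4L$. One of its edges corresponds to the required thread.

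Choose a small edge $e_1$ of this thread with at least $5K$ edges of the thread on each side of it. Starting at the block of $e_1$ and going along $e_1$, write the next part of the thread as
\[P_1,\ e_1,\ i_1,\ f_1,\ P_2,\ e_2,\ i_2,\ f_2,\ \dots,\ P_K,\ e_K,\ i_K,\ f_K.\]
Here the $P_j$ are blocks, the $i_j$ are colours, and the $e_j$ and $f_j$ are edges. We say that this step \emph{exposes} $P_1,\dots,P_K$ and $i_1,\dots,i_K$. Choose $j\in\{1,\dots,K\}$ uniformly at random, release $i_j$, and call $(e_j,f_j)$ its \emph{cut pair}.

The values in a two-element block sum to $1$. So \eqref{eq:locked} gives $y_{e_{j+1}}=1-y_{f_j}\le y_{e_j}$ for $j<K$. Hence, at the time of the cut,
\begin{equation}\label{eq:small}
y_{e_j}<1/K\qquad\text{for all }j\le K.
\end{equation}

\medskip
Each cut releases a colour. Each move causes a split, or makes an element cease to be small, or brings the total of an unreleased colour to an integer. Thus the procedure ends after a bounded number of steps. Let $T$ be the set of elements with final value $1$. It consists of a basis of each original layer, and $y$ is a martingale ending at the indicator vector of $T$.

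If some element of colour $i$ reaches value $1$ while $i$ is unreleased, let $g_i$ be the first such element. At that moment the total of $i$ is $\max(1,s_i)<2$, so $g_i$ is unique. Put $g_i$ in $Z$ if $T$ has another element of colour $i$. For each cut pair $(e,f)$ with $e,f\in T$, put $e$ in $Z$.

A colour $i$ that is never released appears at most twice on $T$, and if it appears twice then $g_i$ exists. The elements of $T$ in a released colour $i$ are among $g_i$ and the cut pair. Therefore $|Z\cap B_i|\le2$, and $T\sm Z$ has exactly one element of each colour appearing on $T$.

\subsection{Proof of Lemma~\ref{lem:round}}

\begin{claim}\label{clm:once}
No colour or block is exposed twice, and the exposed blocks are pairwise disjoint.
\end{claim}

\begin{proof}
Call an edge \emph{loose} if its colour is released or has no other fractional element. A loose edge is incident to the root, and it stays loose while it is fractional. Call a vertex $v$ other than the root \emph{anchored} if it is joined to the root by a path of at most $2K$ edges which ends in a loose edge, and on which every vertex except the root has degree two. Just after a cut, each exposed vertex is anchored, apart from the released colour, which is never a vertex again.

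An anchored vertex $v$ stays anchored for as long as it remains a vertex. To see this, follow its old path after one more step. A block reached along a fractional edge still has both of its edges. A colour reached along a fractional edge is still locked and of degree two, unless it has been released or has lost its other edge. In those cases the edge by which we reached it is loose, and we stop there.

A vertex being exposed is more than $2K$ edges from both ends of a thread, so it is not anchored. This proves the first assertion. The second follows because an exposed block has two elements and can only be split into singletons.
\end{proof}

\noindent\emph{Proof of (a).} Condition on the history up to the moment when $g_i$ is defined. The expected number of other elements of colour $i$ in $T$ is then $\max(0,s_i-1)$. So $g_i\in Z$ with conditional probability at most $\max(0,s_i-1)\le\eta$.

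Now condition on the history just before the random choice in a cut, and fix $j$. By \eqref{eq:small}, the probability that $i_j$ is released in this step and $e_j$ ends up in $T$ is at most $K^{-2}$. With Claim~\ref{clm:once}, this gives $\EE|Z\cap B_i|\le\max(0,s_i-1)+K^{-2}$. The remaining bound follows from
\[s_i=\EE|T\cap B_i|=\PP(T\cap B_i\ne\emptyset)+\EE|Z\cap B_i|.\]

\noindent\emph{Proof of (b).} Call a block \emph{relevant} if it is not spanned by $H$ together with the blocks before it. This is determined as soon as the block is created. When a relevant block is split, at least one part is relevant. When any other block is split, neither part is.

At the end all blocks are singletons, and the relevant ones form a basis of $M/H$. They lie in $T$, because an element of value $0$ is spanned by the blocks before it. So $\crk((T\sm Z)\cup H)$ is at most the number of relevant elements of $Z$.

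At most $\crk(H)$ of the blocks $\{g_i\}$ are relevant. By Claim~\ref{clm:once}, at most $\crk(H)$ of the exposed blocks are relevant. The two conditional bounds in the proof of (a) now show that the expected number of relevant elements of $Z$ is at most $\eta\crk(H)+K^{-2}\crk(H)$.

\medskip\noindent\emph{Proof of (c).} Let $\hat y_e=y_e$ while $e$ is small, and $\hat y_e=1/K$ afterwards. Put
\[\Phi=\sum_{e\in C}(2\hat y_e-K\hat y_e^2)\qquad\text{and}\qquad\theta=\frac1{400L}.\]
Initially $\Phi\le2x(C)$, and at the end $\Phi\ge|T\cap C|/K$. By Markov's inequality, it suffices to show that $e^{\theta\Phi}$ is a supermartingale.

The value of $\Phi$ changes only in a move whose cycle contains $r\ge1$ small elements of $C$. In such a move $r\le100KL$ and $|\delta|\le1/K$. The change in $\Phi$ is $a\delta-Kr\delta^2$, where $a$ is determined before the move and $|a|\le2r$. Put $\xi=\theta a\delta$. Then $|\xi|\le1/2$ and $\xi^2\le4\theta^2r^2\delta^2\le\theta Kr\delta^2$. Thus $e^{\theta\Phi}$ is multiplied by at most $e^{\xi-\xi^2}\le1+\xi$, which has conditional expectation $1$.\qed

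\section{Almost transversal bases: proof of Lemma~\ref{key:peel}}\label{sec:peel}

Put $k_0=\lceil\Delta L^2\rceil$ and $\Theta=\Delta/(2L)$. We may assume that $k>k_0$, as otherwise the empty family will do. We construct sets $W=W_k\supseteq W_{k-1}\supseteq\dots\supseteq W_{k_0}$, each with a layering, such that the following hold for $W_j$.
\begin{enumerate}[label=(\roman*)]
\item Every layer is uniformly dense. A layer of rank $\rho$ has density $d$ with
\[|d-j|\le\Delta+2\Theta\ln(n/\rho)\le2\Delta.\]
\item Every colour has at most $j+10\Delta L$ elements in $W_j$.
\end{enumerate}
As $W$ is balanced, it spans $M$ and satisfies (ii). Apply Lemma~\ref{lem:split} to $M|W$. Balancedness gives $d_1\le k+\Delta$ and $d_l\ge k-\Delta$, so (i) holds for $j=k$.

Round $j$, for $j=k,k-1,\dots,k_0+1$, is as follows. Let $x$ be equal to $1/d$ on each layer of density $d$, and put
\[K=\lceil\sqrt{j/\Delta}\,\rceil\qquad\text{and}\qquad\eta=11\Delta L/j<1.\]
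By (i) and (ii), we have $x_e\le2/j<1/K$ and $s_i\le(j+10\Delta L)/(j-2\Delta)\le1+\eta$. Let $T^{(j)}$ and $Z^{(j)}$ be given by Lemma~\ref{lem:round}, and set $W_{j-1}=W_j\sm T^{(j)}$. We add $T^{(j)}\sm Z^{(j)}$ to our family.

Note that $\eta+K^{-2}\le12\Delta L/j$. Using Lemmas~\ref{lem:round}(b) and~\ref{lem:completion}, choose a completion of the new set in each $U_a$, so that each element is used with probability at most $12\Delta L/j$ given the earlier rounds.

We stop the process if (ii) fails, or if some layer $P$ of $W_j$, of density $d$, has a proper flat $G$ that violates
\begin{equation}\label{eq:thin}
|T^{(j)}\cap(P\sm G)|\le\Theta|P\sm G|/d.
\end{equation}

\begin{claim}
If \eqref{eq:thin} holds throughout round $j$, then $W_{j-1}$ has a layering satisfying (i).
\end{claim}

\begin{proof}
Let $P$ be a layer of $W_j$, of rank $\rho$ and density $d$, and let $P'=P\sm T^{(j)}$. For every flat $G$ of $P$,
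\[|P'\sm G|\ge(1-\Theta/d)|P\sm G|\ge(d-\Theta)(\rho-\rk_PG).\]
Since $d>\Theta$, no proper flat contains $P'$. So $P'$ has rank $\rho$ and density $d-1$, and the inequality above gives
\[|P'\cap G|-(d-1)\rk_PG\le\Theta(\rho-\rk_PG).\]
The left-hand side is also at most $\rk_PG$, as $P$ is uniformly dense. Now split $P'$ as in Lemma~\ref{lem:split}. A new layer of rank $\rho'$ has density within $2\Theta\ln(\rho/\rho')$ of $d-1$, and hence within $\Delta+2\Theta\ln(n/\rho')$ of $j-1$.
\end{proof}

We next show that the process is unlikely to stop early. The lower bound on $\Delta$ gives
\[2K+8000KL^2\le2\cdot10^4\sqrt{n/\Delta}\,L^2\le\Theta.\]
Apply Lemma~\ref{lem:round}(c) with $C=P\sm G$ and $z=20L|C|/d$. It shows that \eqref{eq:thin} fails with probability at most $n^{-20|C|/d}$. There are at most $n$ rounds and at most $n$ layers in each. By Lemma~\ref{lem:count}, the probability that \eqref{eq:thin} ever fails is at most $n^{-3}$.

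For (ii), fix a colour $i$ and consider its excess $|W_j\cap B_i|-j$, which starts at no more than $\Delta$. The excess rises only if $T^{(j)}$ misses colour $i$, and then by one. When the excess is non-negative, (i) gives $s_i\ge1-2\Delta/j$. By Lemma~\ref{lem:round}(a), it then rises with probability at most $3\Delta/j$. By \eqref{eq:tail}, with probability at least $1-n^{-5}$ there are at most $6\Delta L+5L$ such rises. In that case the excess always stays below $10\Delta L$.

Two more applications of \eqref{eq:tail}, with $\mu=12\Delta L^2$ and $z=5L$, give the following with high probability. Each element lies in at most $25\Delta L^2$ of the completions, and each colour has at most $25\Delta L^2$ elements in $\bigcup_jZ^{(j)}$.

Fix an outcome in which these bounds hold and the process does not stop early. The family has size $k-k_0\ge k-2\Delta L^2$. The number of its sets that contain colour $i$ is
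\[|W\cap B_i|-|W_{k_0}\cap B_i|-\sum_j|Z^{(j)}\cap B_i|\ge(k-\Delta)-(k_0+10\Delta L)-25\Delta L^2.\]
So each colour is missing from at most $30\Delta L^2$ of them.\qed

\section{Completing the bases: proof of Lemma~\ref{key:complete}}\label{sec:complete}

Put $\beta=m/L^3$, so that $\beta^3>n$ and $t\le D\beta$. We define three kinds of \emph{test sets}, where $H$ always denotes a proper flat.
\begin{enumerate}[label=(T\arabic*)]
\item The sets $\bigcup_{i\in I}B_i\sm H$, where $I\ne\emptyset$ and $\rk(H)\le\min(n/2,\beta|I|)$.
\item The sets $\bigcup_{i\notin J}B_i\sm H$, where $|J|\le\min(n/2,\beta\crk(H))$.
\item The sets $\bigcup_{a\notin J}X_{c,a}\sm H$, where $T_c\su H$ and $|J|\le\min(N/2,\beta\crk(H))$.
\end{enumerate}
Their sizes are at least $n|I|/2$, $n\crk(H)/2$ and $n\crk(H)/100$, respectively. Let $\cQ_0$ consist of the first two kinds and $\cQ_1$ of the third. Note that $\cQ_0$ contains the colour classes and the complements of the proper flats.

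We first check \eqref{eq:tests}. There are at most $n^r(n^2+1)^{\beta r}\le\exp(4mr/L^2)$ sets of type (T1) with $|I|=r$. Each contributes at most $\exp(-mr/(2L))$, so all sets of type (T1) together contribute at most $n^{-2}$. For a set $Q$ of type (T2) or (T3), put $d=n/100$. Then $|Q|\ge d|J|/\beta$, and hence
\[\exp\Big(-\frac{m|Q|}{nL}\Big)\le n^{-2|J|}\cdot n^{-20|Q|/d}.\]
For fixed $c$ and $J$, the sets of type (T3) are complements of proper flats in the restriction of $M/T_c$ to $\bigcup_{a\notin J}X_{c,a}$. This matroid is a disjoint union of at least $d$ bases, so Lemma~\ref{lem:count} applies to it. Summing over $J$ gives at most $2n^{-5}$ for each $c$. The same argument applies to (T2), and \eqref{eq:tests} follows.

Now let $R$ be as in the statement. We enlarge the sets one step at a time, and write $R^*$ for the set of elements of $R$ used so far. An \emph{augmentation} replaces one current set $T$ by a rainbow independent set of size $|T|+1$. The new set must span $T$, contain all colours of $T$, and consist of elements of $T$ and at most seven elements of $R\sm R^*$. Elements dropped from $T$ are not used again.

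Let $V$ be the sum of the coranks of the current sets. Each colour is missing from at most $D$ of them, so $V\le nD$. We shall maintain the condition
\begin{equation}\label{eq:fresh}
|Q\cap R^*|\le\frac{m|Q|}{4n}\qquad\text{for every test set }Q.
\end{equation}

\begin{claim}\label{clm:aug}
Suppose that $V>0$ and \eqref{eq:fresh} holds. Let $F\su R$ with $|F|<Vm/(1000D)$. Then there is an augmentation that uses no element of $F$.
\end{claim}

\begin{proof}
Suppose not. Call the elements of $R\sm(R^*\cup F)$ \emph{available}. By typicality and \eqref{eq:fresh},
\begin{equation}\label{eq:blocked}
\text{a test set $Q$ with no available element satisfies }|F\cap Q|\ge m|Q|/(4n).
\end{equation}
Let $T$ be the current version of $T_c$, and suppose that $q_c:=\crk(T)>0$. Define a digraph on the colours. There is an arc $i\to i'$ if some available $u\in B_i\cap\spn(T)$ has the property that its circuit in $T\cup\{u\}$ contains an element of $T$ of colour $i'$. Call a colour \emph{terminal} if it has an available element outside $\spn(T)$.

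There is no path of length at most six from a colour missing from $T$ to a terminal colour. Otherwise take a shortest one, $i_0\to\dots\to i_r$. Let $u_0,\dots,u_{r-1}$ witness its arcs, and let $u_r$ witness that $i_r$ is terminal. By minimality, the circuit of $u_l$ avoids the colours $i_{l+2},\dots,i_r$. So, for $l=r-1,\dots,0$ in turn, we can exchange $u_l$ for the element of $T$ of colour $i_{l+1}$ without changing the span. Adding $u_r$ then gives an augmentation.

Let $I_j$ be the set of colours reachable in at most $j$ steps from a missing colour, so that $|I_0|=q_c$. Let $J_j$ be the set of colours from which a terminal colour is reachable in at most $j$ steps. Since $I_3$ and $J_3$ are disjoint, one of them has size at most $n/2$. Write $f_c$ for the number of elements of $F$ whose colour is missing from $T$, and $f'_c$ for the number in $\bigcup_aX_{c,a}$. We show that
\begin{equation}\label{eq:qc}
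q_c\le\frac{8f_c}{m}+\frac{400f'_c}{m}+\frac{8|F|}{\beta m}.
\end{equation}

Suppose first that $|I_3|\le n/2$. As $\beta^3>n$, there is a least $j\le2$ with $|I_{j+1}|\le\beta|I_j|$. Let $H$ be the span of the elements of $T$ with colours in $I_{j+1}$. No colour in $I_j$ is terminal, so the set $\bigcup_{i\in I_j}B_i\sm H$, of type (T1), has no available element. By \eqref{eq:blocked}, it contains at least $m|I_j|/8$ elements of $F$. If $j=0$, this gives $f_c\ge mq_c/8$. If $j\ge1$, then $|I_j|>\beta q_c$, and so $|F|\ge\beta mq_c/8$.

Now suppose that $|J_3|\le n/2$. If $|J_0|\le\min(n/100,\beta q_c)$, let $J$ be the set of indices $a$ for which $U_a$ has a terminal colour. By the definition of a frame, $|J|\le|J_0|$. So $\bigcup_{a\notin J}X_{c,a}\sm\spn(T)$ is of type (T3). It has no available element, and thus $f'_c\ge mq_c/400$.

In the remaining case, $|J_0|>\min(n/100,\beta q_c)$. Choose $j\le2$ with $|J_{j+1}|\le\beta|J_j|$, and let $H$ be the span of the elements of $T$ with colours outside $J_j$. Every colour in $J_j$ appears on $T$, so $\crk(H)\ge|J_j|$. The set $\bigcup_{i\notin J_{j+1}}B_i\sm H$ is of type (T2) and has no available element. Hence
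\[|F|\ge m|J_j|/8\ge(m/8)\min(n/100,\beta q_c).\]
Since $V\le nD$, we have $|F|<nm/1000$. It follows that $|F|\ge\beta mq_c/8$. This proves \eqref{eq:qc} in all cases.

As the family is $D$-sparse, both $\sum_cf_c$ and $\sum_cf'_c$ are at most $D|F|$. Summing \eqref{eq:qc} and using $t\le D\beta$, we get $V\le416D|F|/m<V$, a contradiction.
\end{proof}

While $V>0$ and \eqref{eq:fresh} holds, repeated use of Claim~\ref{clm:aug} gives at least $Vm/(7000D)$ augmentations whose sets of new elements are pairwise disjoint. We perform one of them, chosen uniformly at random. Each step lowers $V$ by one, and $V\le n^2$. So, for each element of $R$, the conditional probabilities that it is used sum to at most
\[\pi:=15000DL/m\le0.015.\]
By typicality and \eqref{eq:tail}, the final set $R^*$ satisfies, for each test set $Q$,
\[\PP\big(|Q\cap R^*|\ge4\pi m|Q|/n+7z\big)\le e^{-z}.\]
First take $z=m|Q|/(nL)$. By \eqref{eq:tests}, with probability at least $1-1/n$ the condition \eqref{eq:fresh} never fails, and then the process reaches $V=0$. Next take $z=20L|Q|/n$, for $Q$ a colour class or the complement of a proper flat. By Lemma~\ref{lem:count}, applied to $M$ with $d=n$, we see that \eqref{eq:used} also holds with high probability.\qed

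\section{Packing: proof of Theorem~\ref{thm:main}}\label{sec:main}

We may assume that $n$ is large. Set
\begin{align*}
\Delta_1&=10^4n^{1/3}L^2,&D_1&=30\Delta_1L^2,&m_1&=\lceil n^{2/3}\rceil,\\
\Delta_2&=2\cdot10^5D_1L,&D_2&=30\Delta_2L^2,&m_2&=\lceil10^6D_2L\rceil,
\end{align*}
and $k=\lfloor n/2\rfloor-m_1-m_2$. Note that $m_2=O(n^{1/3}L^8)$.

The collection $\cQ_1$ in Lemma~\ref{key:complete} depends on the family, and the family has to avoid the reservoir. To keep the two independent where it matters, we divide $\Omega$ into halves and take the frames for each half from the other one.

Pair up the bases $B_1,\dots,B_n$, leaving one over if $n$ is odd. Apply Greene's theorem to each pair, with $|X|=\lfloor n/2\rfloor$. Put one of the two resulting bases in $\Omega_1$ and the other in $\Omega_2$. If a basis is left over, divide it as evenly as possible. Then each $\Omega_j$ contains a frame of $\lfloor n/2\rfloor$ bases, is a union of at most $\lceil n/2\rceil$ independent sets, and has $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$ elements of each colour.

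Choose disjoint random sets $R_1,R_2,S_1,S_2\su\Omega$. Each element, independently, goes into each $R_j$ with probability $m_1/n$ and into each $S_j$ with probability $m_2/n$. Let $W_j$ be the set of elements of $\Omega_j$ in none of these four sets.

\begin{claim}\label{clm:random}
With high probability, the following hold for $j=1,2$.
\begin{enumerate}[label=(\alph*),nosep]
\item $W_j$ is $(k,\Delta_1)$-balanced.
\item $R_j$ is $(m_1,\Delta_1)$-balanced, and $|R_j\sm H|\ge(m_1-\Delta_1)|\Omega\sm H|/n$ for every flat $H$.
\item $\Omega_{3-j}\sm R_j$ contains a frame.
\end{enumerate}
\end{claim}

\begin{proof}
Suppose that $|Q|\le an$, where $a\ge1$. Then $|Q\cap W_j|$ and $|Q\cap R_j|$ are binomial with variance at most $4m_1a$. By Bernstein's inequality, each is within $\Delta_1a/4$ of its mean, except with probability at most $\exp(-aL^3)$. We apply this to
\begin{itemize}[nosep]
\item the colour classes, with $a=1$;
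\item the flats of rank $r\ge1$, of which there are at most $n^{2r}$, with $a=r$;
\item the sets $\Omega\sm H$ for proper flats $H$, with $a=|\Omega\sm H|/n\ge\crk(H)$;
\item the sets $\Omega_j\sm H$ for proper flats $H$, with $a=|\Omega_j\sm H|/\lfloor n/2\rfloor\ge\crk(H)$.
\end{itemize}
For the last two kinds, the union bound is provided by Lemma~\ref{lem:count}, applied to $M$ and to $M|\Omega_j$. This gives (a) and (b).

For (c), form $\lfloor n/20\rfloor$ disjoint groups of ten bases from the frame in $\Omega_{3-j}$. Reveal $R_j$ on the bases of a group one at a time, and keep the elements outside $R_j$. If the elements kept so far have corank $r$, then the next basis has $r$ elements that are independent over them. Each of these is lost with probability $m_1/n$. So the expected final corank is at most $n(m_1/n)^{10}=O(n^{-7/3})$. With high probability, then, every group contains a basis avoiding $R_j$, and these bases form a frame.
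\end{proof}

Fix $j\in\{1,2\}$. Below, every choice is made by a fixed rule from the stated data, and we give up if a hypothesis fails. We show that we give up with probability $o(1)$.

We shall twice use the following observation. Suppose that each element of the union of the test sets under consideration lies in a random set independently, with a common probability between $m/n$ and $1.1m/n$. By Bernstein's inequality, $m$-typicality fails for a given $Q$ with probability at most $2\exp(-m|Q|/(20n))$. By \eqref{eq:tests}, the random set is then $m$-typical for these test sets with high probability.

\medskip\noindent\emph{First stage.} Apply Lemma~\ref{key:peel} to $W_j$, using the original frame in $\Omega_{3-j}$. We obtain a $D_1$-sparse family of size at least $k-2\Delta_1L^2$ and at most $n\le D_1m_1/L^3$. Let $\cQ_0$ and $\cQ_1$ be given by Lemma~\ref{key:complete} with $m=m_1$.

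The collection $\cQ_0$ is deterministic. The collection $\cQ_1$ depends only on $W_j$, and its members lie in $\Omega_{3-j}$. As $R_j\cap\Omega_{3-j}$ is independent of $W_j$, with high probability $R_j$ is $m_1$-typical for both collections. So we get a set $R_j^*\su R_j$ satisfying \eqref{eq:used}, and at least $k-2\Delta_1L^2$ disjoint transversal bases in $W_j\cup R_j^*$.

\medskip\noindent\emph{Second stage.} By Claim~\ref{clm:random}(b) and \eqref{eq:used}, the set $R_j\sm R_j^*$ is $(m_1,\Delta_2)$-balanced. Here we use that $\Delta_1+10^5D_1L\le\Delta_2$ and $|\Omega\sm H|/n\ge\crk(H)$. Apply Lemma~\ref{key:peel} to this set, using a frame in $\Omega_{3-j}\sm R_j$. We obtain a $D_2$-sparse family of size at least $m_1-2\Delta_2L^2$ and at most $m_1\le D_2m_2/L^3$. Apply Lemma~\ref{key:complete} with $m=m_2$.

Again $\cQ_0$ is deterministic. The new $\cQ_1$ depends only on $W_j$ and $R_j$, and its members lie in $\Omega_{3-j}\sm R_j$. Given $W_j$ and $R_j$, the elements of $\Omega_{3-j}\sm R_j$ lie in $S_j$ independently with probability $m_2/(n-m_1)$. So with high probability $S_j$ is $m_2$-typical for both collections. We get at least $m_1-2\Delta_2L^2$ disjoint transversal bases in $(R_j\sm R_j^*)\cup S_j$.

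\medskip
The two stages use disjoint sets of elements, and so do the two values of $j$. With high probability all four steps succeed. The total number of disjoint transversal bases is then at least
\[2(k-2\Delta_1L^2)+2(m_1-2\Delta_2L^2)\ge n-1-2m_2-8\Delta_2L^2=n-O(n^{1/3}L^8).\]
This proves Theorem~\ref{thm:main}.\qed

\section{Proofs of simple matroid lemmas}\label{sec:simple}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
We show that, for each integer $a\ge1$, at most $n^{4a}$ flats $G$ have $|P\sm G|\le ad$. A minor of $P$ of rank at most $a$ has at most $(n^2+1)^a$ flats, so we may assume that $\rho>a$.

Choose $\rho-a$ elements in turn, each uniformly at random outside the span of the previous ones. When that span has rank $\rho-r$, there are at least $dr$ choices. So a given flat $G$ with $|P\sm G|\le ad$ contains all the chosen elements with probability at least
\[\prod_{r=a+1}^{\rho}\Big(1-\frac ar\Big)=\binom{\rho}{a}^{-1}\ge n^{-a}.\]
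At most $(n^2+1)^a$ flats contain the chosen elements. The number of such $G$ is therefore at most $n^a(n^2+1)^a\le n^{4a}$.

For a proper flat $G$ we have $|P\sm G|/d\ge1$, and so $a=\lceil|P\sm G|/d\rceil$ is at most $2|P\sm G|/d$. Hence the sum in the lemma is at most $\sum_{a\ge1}n^{4a-10a}\le n^{-5}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Let $G_1$ be a non-empty set maximising $|G|/\rk_PG$. Then $G_1$ is a flat and $P|G_1$ is uniformly dense. The matroid $P/G_1$ is loopless, and each of its subsets $S$ satisfies $|S|\le d_1\rk_{P/G_1}(S)$. Continuing in $P/G_1$ gives the required flats.

Put $h_j=|G_j|-d\rk_PG_j$, so that $h_j-h_{j-1}=(d_j-d)\rho_j$. Since $h_0=h_l=0$ and the $d_j$ are non-increasing, all the $h_j$ are non-negative. Both $\rho-\rk_PG_j$ and $\rk_PG_{j-1}$ are at most $\rho-\rho_j$. So $h_j,h_{j-1}\le\Theta(\rho-\rho_j)$, and thus $|d_j-d|\le\Theta(\rho-\rho_j)/\rho_j$. Monotonicity of the densities also gives
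\[-\Theta\le-\frac{h_{j-1}}{\rho-\rk_PG_{j-1}}\le d_j-d\le\frac{h_j}{\rk_PG_j}\le\Theta.\]
Using the first bound if $\rho_j\ge\rho/2$ and the second otherwise, we get
\[|d_j-d|\le2\Theta(1-\rho_j/\rho)\le2\Theta\ln(\rho/\rho_j).\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:completion}]
The vectors $(\PP(u\in X))_{u\in U}$ that can be achieved form a compact convex set. By the separating hyperplane theorem, it suffices to achieve $\EE w(X)\le\gamma w(U)$ for each non-negative weighting $w$ of $U$.

Choose $X$ greedily, in order of increasing weight. For $\tau\ge0$ let $U_\tau=\{u\in U:w_u\le\tau\}$. The number of elements of $X$ of weight greater than $\tau$ is $\crk(T\cup U_\tau)$. Its expectation is at most $\gamma\crk(U_\tau)=\gamma|U\sm U_\tau|$. Integrating over $\tau$ gives the result.
\end{proof}

\end{document}
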